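\documentclass[11pt]{amsart}

\usepackage[left=3cm, right=3cm, bottom=3cm, top=3cm]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\ct}{ct}

\begin{document}

\title{Disjoint Lagrangian spheres in Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Fano threefold with its monotone symplectic form contains only a bounded number of pairwise disjoint Lagrangian spheres with primitive homology classes. The proof studies the quantum product on the conifold transition of a large collection of spheres. In a $p$-adic limit this product can be solved explicitly, and the solution forces the quantum period of the threefold to be trivial.
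\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a closed symplectic manifold of dimension $2n$. An old problem, see \cite{ST,Se,KSW}, asks whether the number of pairwise disjoint Lagrangian spheres in $X$ is bounded. When $n$ is even, such spheres have self-intersection $\pm2$, so the middle Betti number is a bound. When $n$ is odd, the intersection form only says that their classes span an isotropic subspace.

The problem is the symplectic counterpart of counting nodes, since a degeneration of a projective manifold with $N$ nodes gives $N$ disjoint Lagrangian vanishing cycles. The number of nodes on a Fano threefold is bounded \cite{N}, and on a quartic in $\C P^{4}$ it is at most $45$ \cite{Va}. These bounds say nothing about disjoint spheres which do not vanish in a common degeneration.

In the exact setting, Seidel \cite{Se} obtained bounds for Liouville manifolds with a dilation, and his method was extended in \cite{GP,Li}. For closed manifolds with semisimple quantum cohomology, spectral invariants bound the number of disjoint monotone Lagrangians with non-zero Floer cohomology \cite{EP}. This does not apply to the quartic threefold, whose quantum cohomology is not semisimple even in even degrees. In the other direction, Keating--Smith--Wemyss \cite[Proposition 6.11]{KSW} recently found a closed symplectic 6-manifold with infinitely many pairwise disjoint Lagrangian spheres. Their construction uses irrational fluxes. In this article we study the monotone case, and show that homologically primitive spheres cannot behave in this way in any Fano threefold.

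\subsection{Main results}
We call a closed connected symplectic manifold $(X,\omega)$ \textit{monotone} if $[\omega]=c_{1}(X)$ in $H^{2}(X;\mathbb{R})$. Its \textit{quantum period} is the series
$$
G_{X}(x)=1+\sum_{d\geq2}\ \sum_{c_{1}(B)=d}\langle \psi^{d-2}[pt]\rangle_{B}\,x^{d}
$$
of genus zero descendant Gromov--Witten invariants, see Section 2.1.

\begin{theorem}\label{main}
Let $X$ be a closed monotone symplectic 6-manifold such that $H_{3}(X;\Z)$ is torsion-free and $G_{X}\neq1$. Then there is a prime $p$ with the following property. For every $e\geq1$ there is a number $N$ such that any collection of pairwise disjoint Lagrangian spheres in $X$ has at most $N$ members whose homology class is non-zero modulo $p^{e}$.
\end{theorem}

Every smooth Fano threefold satisfies the assumptions. Its third homology is torsion-free by the classification, see \cite{IP} and the introduction of \cite{OR}. The quantum periods of all 105 families are computed in \cite{CCGK}, and none is constant. A primitive class is non-zero modulo every prime, so we obtain the following.

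\begin{corollary}\label{fano}
Let $X$ be a smooth Fano threefold with a K\"ahler form in the class $c_{1}(X)$. Then the number of pairwise disjoint Lagrangian spheres in $X$ with primitive homology classes is bounded.
\end{corollary}

For the quartic every prime works.

\begin{corollary}\label{quartic}
Let $X\subset\C P^{4}$ be a smooth quartic and let $m\geq2$. Then the number of pairwise disjoint Lagrangian spheres in $X$ whose classes are not divisible by $m$ is bounded. In particular, the number of pairwise disjoint spheres each of which is the image of a vanishing cycle under a symplectomorphism is bounded.
\end{corollary}

Theorem \ref{main} also gives a recurrence statement for symplectomorphisms which need not be isotopic to the identity.

\begin{corollary}\label{recurrence}
Let $X$ be as in Theorem \ref{main}, let $S$ be a Lagrangian sphere with $[S]\neq0$, and let $\phi$ be a symplectomorphism of $X$. Then the set $\lbrace k\in\Z\mid \phi^{k}(S)\cap S\neq\emptyset\rbrace$ has bounded gaps in $\Z$.
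\end{corollary}

These results have two limitations. They say nothing about null-homologous spheres, or about a sequence of spheres whose classes tend to zero $p$-adically. Also, the proof uses compactness and Ramsey's theorem, and we do not extract a value of $N$ from it.

Now we describe the proof. A large collection of disjoint spheres satisfies many homological relations. The 4-chains which realize these relations become divisor classes $D_{i}$ on the conifold transition $Y$ of Smith--Thomas--Yau \cite{STY}, so they deform the quantum product of $X$. Such chains were used as bulk deformations in Lagrangian Floer theory by Sun \cite{Su}, with corrections from holomorphic cylinders. We work with closed curves in $Y$ instead, using the comparison of Li--Ruan \cite{LR}. The poles of the quantum product at a transition were studied for projective varieties in \cite{IX,LLW}.

By Ramsey's theorem we can find $p^{\nu}$ spheres which are indistinguishable to high $p$-adic accuracy, and we give all of them the same deformation parameter $a$. As $\nu\rightarrow\infty$ their total effect on the quantum product of $X$ disappears, because $p^{\nu}\rightarrow0$ in $\Z_{p}$. However, the first sphere still carries a non-trivial function $w(a)$. Associativity gives two facts about it. First, $G_{X}$ is the constant term of $e^{xw(a)}$, in the spirit of Tonkonog's formula \cite{To} for monotone tori. Second,
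$$
w(a)=w_{0}+\delta\,(a-1)^{k}a^{-k\tau},\qquad \tau\in\Z_{p}.
$$
For a suitable $p$ these two facts contradict $G_{X}\neq1$.

\subsection{Future questions}
The homological assumption enters the proof only in Lemma \ref{inert}. Without it the limiting equations contain more unknown functions, and we have not been able to solve them.

\begin{question}
Is the number of pairwise disjoint null-homologous Lagrangian spheres in a Fano threefold bounded?
\end{question}

\begin{question}
Does a smooth quartic threefold contain $46$ pairwise disjoint Lagrangian spheres?
\end{question}

The article is organized as follows. Section 2 collects facts about quantum periods, conifold transitions and $p$-adic series. Section 3 describes the quantum product of a conifold transition. In Section 4 we take the $p$-adic limit and solve the resulting equations. In Section 5 we choose the prime and prove the results above.

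\section{Preliminaries}

Homology and cohomology in even degrees are taken modulo torsion. On a closed 6-manifold we identify $H^{4}$ with $H_{2}$ and write $(\cdot,\cdot)$ for the Poincar\'e pairing. All Gromov--Witten invariants have genus zero. Every symplectic 6-manifold is semipositive, so its three-point invariants are integers on integral classes and define an associative quantum product $*$, see \cite[Chapters 7 and 11]{MS}. We write $Q^{\beta}$ for the Novikov monomial of a class $\beta\in H_{2}$.

\subsection{The quantum period}
Let $X$ be a closed monotone 6-manifold and put $V=H^{ev}(X;\Q)$. Let $U_{X}\in \mathrm{End}(V)[x]$ be quantum multiplication by $c_{1}(X)$, with $Q^{B}$ replaced by $x^{c_{1}(B)}$. Put $\theta=x\,\partial/\partial x$, and let $\varepsilon\in V^{*}$ be the coefficient of the unit. Since $U_{X}(0)$ is nilpotent and $\varepsilon\circ U_{X}(0)=0$, there is a unique $\mathfrak{m}\in V^{*}[[x]]$ with
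\begin{equation}\label{qde}
\theta\mathfrak{m}=\mathfrak{m}\circ U_{X},\qquad \mathfrak{m}|_{x=0}=\varepsilon.
\end{equation}
Uniqueness holds over any field of characteristic zero. The series $\mathfrak{m}(1)$ is the unit component of Givental's $J$-function, which is the quantum period $G_{X}$, see \cite{CCGK}. We only use this description of $G_{X}$.

\subsection{Conifold transitions}
Let $S_{s}$ be finitely many pairwise disjoint Lagrangian spheres in $X$. A conifold transition $Y$ replaces a neighborhood of each $S_{s}$ by a neighborhood of a 2-sphere $E_{s}$ with normal bundle $\mathcal{O}(-1)^{\oplus2}$. There are two choices at each sphere.

\begin{theorem}[{\cite[Theorem 2.9]{STY}}]\label{sty}
Suppose that $\sum_{s}\lambda_{s}[S_{s}]=0$ in $H_{3}(X;\Z)$ with all $\lambda_{s}\neq0$. Then one of the conifold transitions $Y$ has a symplectic form for which all $E_{s}$ are symplectic.
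\end{theorem}

We use the form constructed there, which is a small perturbation of $\omega$ away from the spheres. Let $X^{\circ}=X\setminus\bigcup S_{s}=Y\setminus\bigcup E_{s}$. Since $E_{s}$ has codimension four, $X^{\circ}$ and $Y$ have the same $H_{2}$ and $H^{2}$. This gives a surjection $\pi:H_{2}(Y)\rightarrow H_{2}(X)$. We orient $S_{s}$ so that its linking sphere is homologous to $E_{s}$. The sequence of the pair $(X,X^{\circ})$ then reads
\begin{equation}\label{seq}
0\rightarrow H^{2}(X)\rightarrow H^{2}(Y)\rightarrow\bigoplus_{s}\Z\rightarrow H_{3}(X;\Z),
\end{equation}
where the middle map is $D\mapsto(D\cdot E_{s})_{s}$ and the last one is $(\lambda_{s})\mapsto\sum\lambda_{s}[S_{s}]$. The class $H=c_{1}(Y)$ is the image of $c_{1}(X)$, so $H\cdot E_{s}=0$.

The next proposition is the comparison of Li--Ruan \cite{LR}, combined with monotonicity. We recall how it follows from their degeneration formula, since we need the first two items as well as the sum formula.

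\begin{proposition}\label{liruan}
Let $X$ be monotone and let $Y$ be as above.
\begin{enumerate}
\item In non-zero classes $\beta$ with $H\cdot\beta\leq0$, the only contributions to the invariants of $Y$ come from the $k$-fold covers of the curves $E_{s}$. Each contributes $1/k^{3}$ to the invariant without insertions.
\item For each $d>0$, only finitely many classes with $H\cdot\beta=d$ have non-zero invariants with even insertions.
\item For $\gamma_{1},\dots,\gamma_{r}\in H^{4}(Y)\cup H^{6}(Y)$ and $c_{1}(B)>0$,
$$
\sum_{\pi(\beta)=B}\langle\gamma_{1},\dots,\gamma_{r}\rangle^{Y}_{\beta}=\langle\pi\gamma_{1},\dots,\pi\gamma_{r}\rangle^{X}_{B},
$$
where $\pi$ sends the point class to the point class.
\end{enumerate}
\end{proposition}
\begin{proof}
By the divisor and unit axioms we may assume that all insertions have degree $4$ or $6$. We represent them by cycles in $X^{\circ}$ away from the spheres. Cut $X$ and $Y$ along the boundaries of small neighborhoods of the $S_{s}$ and of the $E_{s}$. Up to deformation, both cuts have the same outer piece $X_{+}$, with a divisor $\Sigma$ whose components are copies of $\C P^{1}\times\C P^{1}$. The inner pieces are quadric threefolds for $X$, and copies of $\mathbb{P}(\mathcal{O}(-1)^{\oplus2}\oplus\mathcal{O})$ for $Y$. In both cases the first Chern class of an inner piece is three times the class of its divisor.

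Consider a term of the degeneration formula in Chern degree $d$, with $l\geq1$ contact points of total order $t\geq l$. The outer part has Chern number $d-3t+2t=d-t$. Apart from the marked points, its moduli space therefore has real virtual dimension $2(d-2t+l)<2d$. The insertions all lie on the outer part and impose $2d$ conditions. So this term vanishes.

It remains to consider curves without contact points. In the inner pieces these are only the covers of the $E_{s}$, which contribute $1/k^{3}$ by the Aspinwall--Morrison formula \cite{Vo}. In the outer piece they give relative invariants of $(X_{+},\Sigma)$ in classes coming from $H_{2}(X^{\circ})=H_{2}(Y)$. These enter the formula for $Y$ one class at a time, and the formula for $X$ summed over the fibers of $\pi$. This proves (3). For the form on $X_{+}$ obtained from $X$, the area of such a class $\beta$ is $\omega(\pi\beta)=H\cdot\beta$. Positivity of area gives (1), and Gromov compactness gives (2).
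\end{proof}

\subsection{Constant terms of $p$-adic series}
Fix a prime $p$. We write $\Z_{(p)}$ for the localization of $\Z$ at $p$ and $\Z_{p}$ for the $p$-adic integers. Put
$$
a=1+T,\qquad a^{m}=\sum_{r\geq0}\binom{m}{r}T^{r}\quad(m\in\Z_{p}),\qquad \partial=a\frac{d}{dT}.
$$
We call the elements of $\Q\otimes\Z_{p}[[T]]$ \textit{bounded} series.

\begin{lemma}\label{mean}
There is a $\Q_{p}$-linear functional $\ct$ on bounded series such that $\ct(1)=1$ and $\ct(\partial f)=0$ for all $f$. It satisfies $\ct(a^{m})=0$ for every non-zero $m\in\Z_{p}$.
\end{lemma}
\begin{proof}
By Weierstrass division, every $f\in\Z_{p}[[T]]$ can be written uniquely as
$$
f=\sum_{0\leq r<p^{\nu}}f_{r}a^{r}+(a^{p^{\nu}}-1)h,\qquad f_{r}\in\Z_{p},\quad h\in\Z_{p}[[T]].
$$
Put $\ct_{\nu}(f)=f_{0}$. Differentiating the formula shows that $\ct_{\nu}(\partial f)\in p^{\nu}\Z_{p}$. Let $\ct$ be the limit of $\ct_{\nu}$ along a non-principal ultrafilter, which exists since $\Z_{p}$ is compact. The last claim follows from $\partial a^{m}=ma^{m}$.
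\end{proof}

\section{The quantum product of a conifold transition}

In this section $X$ is monotone and $H_{3}(X;\Z)$ is torsion-free.

\subsection{Poles along the exceptional curves}
Let $Y$ be as in Theorem \ref{sty}. Define a self-adjoint operator $L$ on $H^{ev}(Y)$ by
$$
(Lu,u')=\sum_{H\cdot\beta>0}\langle u,u'\rangle_{\beta}\,Q^{\beta}.
$$
For homogeneous $u,u'$ only the degree $H\cdot\beta=\frac12(\deg u+\deg u')-2\leq4$ occurs. By Proposition \ref{liruan} the entries of $L$ are Laurent polynomials. Inserting $H$ as a third class shows that their coefficients lie in $\frac{1}{12}\Z$ on integral classes. For $h\in H^{2}(Y)$ let $\partial_{h}$ be the derivation $Q^{\beta}\mapsto(h\cdot\beta)Q^{\beta}$. The divisor axiom and Proposition \ref{liruan}(1) give
\begin{equation}\label{product}
h*u=h\cup u+(\partial_{h}L)u+\sum_{s}(h\cdot E_{s})\,(u,E_{s})\,\frac{Q^{E_{s}}}{1-Q^{E_{s}}}\,E_{s}.
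\end{equation}
So associativity is an identity between rational functions on the torus $\mathrm{Spec}\,\C[H_{2}(Y)]$.

\begin{lemma}\label{divisible}
Suppose that $\gamma\in H^{ev}(Y)$ satisfies $(\gamma,E_{s})=0$ for all $s$. Then for every $s$ the Laurent polynomial $(L\gamma,E_{s})$ is divisible by $1-Q^{E_{s}}$.
\end{lemma}
\begin{proof}
We may assume that $\gamma$ is homogeneous. Then $f_{s}=(H*\gamma,E_{s})$ is a positive multiple of $(L\gamma,E_{s})$, or both vanish. Choose $D\in H^{2}(Y)$ with $D\cdot E_{s}\neq0$ for all $s$. Associativity gives
$$
(D*D,H*\gamma)=(D*H,D*\gamma).
$$
By (\ref{product}), $D*D$ is the only one of these four products which has poles. Hence
$$
\sum_{s}(D\cdot E_{s})^{2}f_{s}\,\frac{Q^{E_{s}}}{1-Q^{E_{s}}}
$$
is a Laurent polynomial. Fix $s$ and a component $Z$ of $\lbrace Q^{E_{s}}=1\rbrace$. If $1-Q^{E_{s'}}$ also vanishes on $Z$, then $E_{s'}=\rho_{s'}E_{s}$ for a rational number $\rho_{s'}$. In that case $f_{s'}=\rho_{s'}f_{s}$, and $1-Q^{E_{s'}}$ agrees with $\rho_{s'}(1-Q^{E_{s}})$ to first order along $Z$. So the polar part along $Z$ is
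$$
\Big(\sum_{s'}\rho_{s'}^{2}\Big)(D\cdot E_{s})^{2}\frac{f_{s}}{1-Q^{E_{s}}}.
$$
The sum is positive, so $f_{s}$ vanishes on $Z$. Since $1-Q^{E_{s}}$ is square-free, the lemma follows.
\end{proof}

Division by $1-Q^{E_{s}}$ introduces no new denominators. Taking $\gamma=H$ we can write
\begin{equation}\label{defg}
(LH,E_{s})=(Q^{E_{s}}-1)\,g_{s}
\end{equation}
for a Laurent polynomial $g_{s}$ in classes with $H\cdot\beta=1$. For any $D\in H^{2}(Y)$ the divisor axiom gives
\begin{equation}\label{LD}
(LD,E_{s})=\partial_{D}(LH,E_{s}).
\end{equation}

\subsection{An adapted basis}
Fix a prime $p$ and a collection of more than $b_{3}(X)$ pairwise disjoint Lagrangian spheres with non-zero homology classes. These classes generate a free submodule of $H_{3}(X;\Z_{(p)})$. By Nakayama's lemma some of them, indexed by a set $J$ with $|J|\leq b_{3}(X)$, form a basis of it. Let $I$ index the other spheres. For $i\in I$ there is a unique relation
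\begin{equation}\label{relation}
[S_{i}]+\sum_{j\in J}m_{ij}[S_{j}]=0,\qquad m_{ij}\in\Z_{(p)}.
\end{equation}
We discard those $j\in J$ for which all $m_{ij}$ vanish. A general combination of the relations (\ref{relation}) then involves every remaining sphere, so Theorem \ref{sty} gives a conifold transition $Y$. We orient the spheres as in Section 2.2, which only changes the signs of the $m_{ij}$.

The relations (\ref{relation}) form a basis of the module of all relations over $\Z_{(p)}$. By (\ref{seq}) there are classes $D_{i}\in H^{2}(Y;\Z_{(p)})$, $i\in I$, with
$$
D_{i}\cdot E_{i'}=\begin{cases}1& i=i',\\ 0& i\neq i',\end{cases}\qquad D_{i}\cdot E_{j}=m_{ij}\qquad(i'\in I,\ j\in J).
$$
Together with a fixed basis $h_{\alpha}$ of $H^{2}(X;\Z)$ they form a basis of $H^{2}(Y;\Z_{(p)})$. The dual basis consists of the $E_{i}$, $i\in I$, and classes $\ell^{\alpha}$. In this basis
\begin{equation}\label{Ej}
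E_{j}=\sum_{i\in I}m_{ij}E_{i}\qquad(j\in J).
\end{equation}
We identify $V$ with the span of $1,h_{\alpha},\ell^{\alpha},[pt]$. The coefficients of $D_{i}$ and $E_{i}$ in a class $u$ are $(u,E_{i})$ and $(u,D_{i})$ respectively.

Now we specialize the Novikov variables by
$$
Q^{\beta}\mapsto x^{H\cdot\beta}\prod_{i\in I}(1+T_{i})^{D_{i}\cdot\beta}.
$$
The entries of $L$ and the $g_{j}$ become power series in the $T_{i}$. Their coefficients are polynomials in $x$ of degree at most four over $\frac1{12}\Z_{(p)}$. The derivation $\partial_{H}$ becomes $\theta$. By Proposition \ref{liruan}(3), the block of $H*$ from $V$ to $V$ equals $U_{X}$ when all $T_{i}=0$.

\subsection{Restriction to a curve}
Let $I_{0}\subset I$ and $D_{*}=\sum_{i\in I_{0}}D_{i}$. We restrict to the formal curve
\begin{equation}\label{curve}
T_{i}=T\quad(i\in I_{0}),\qquad T_{i}=0\quad(i\in I\setminus I_{0}),
\end{equation}
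on which $\partial_{D_{*}}$ becomes $\partial$. Put $N_{j}=\sum_{i\in I_{0}}m_{ij}$. By (\ref{product}), multiplication by $H$ and by $D_{*}$ become the commuting operators
\begin{equation}\label{UC}
\begin{aligned}
U&=H\cup{}+\theta L,\\
C&=D_{*}\cup{}+\partial L+\frac{a}{1-a}\sum_{i\in I_{0}}(\,\cdot\,,E_{i})E_{i}+\sum_{j\in J}\eta_{j}\,(\,\cdot\,,E_{j})E_{j}.
\end{aligned}
\end{equation}
Here $\eta_{j}=N_{j}a^{N_{j}}/(1-a^{N_{j}})$ if $N_{j}\neq0$. If $N_{j}=0$, the term is absent from (\ref{product}) and we put $\eta_{j}=0$.

\begin{lemma}\label{dropout}
Let $W$ be the span of the $E_{i}$ with $i\in I\setminus I_{0}$. On the curve (\ref{curve}) the operators $L$, $U$ and $C$ preserve $W$ and $W^{\perp}$. Hence they act on
$$
W^{\perp}/W=V\oplus\bigoplus_{i\in I_{0}}\langle D_{i}\rangle\oplus\bigoplus_{i\in I_{0}}\langle E_{i}\rangle .
$$
\end{lemma}
\begin{proof}
The operators are self-adjoint, so it is enough to show that they preserve $W$. Let $i\in I\setminus I_{0}$. All terms of (\ref{UC}) which do not involve $L$ annihilate $E_{i}$. It remains to check that $(LE_{i},u)=0$ on the curve for $u\in W^{\perp}$. If $u$ lies in $V$ or is one of the $E_{i'}$, then $(LE_{i},u)$ is divisible by $T_{i}$ by Lemma \ref{divisible}. If $u=D_{i'}$ with $i'\in I_{0}$, the same is true by (\ref{defg}) and (\ref{LD}), because $\partial_{D_{i'}}T_{i}=0$.
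\end{proof}

From now on $L$, $U$ and $C$ denote the operators on $W^{\perp}/W$.

\section{A limit of quantum products}

This section proves the following statement, in which $\ct$ is applied to each coefficient of $x$.

\begin{theorem}\label{limit}
Let $X$ be a closed monotone 6-manifold with $H_{3}(X;\Z)$ torsion-free, let $p$ be a prime and let $e\geq1$. Suppose that $X$ contains arbitrarily large collections of pairwise disjoint Lagrangian spheres whose classes are non-zero modulo $p^{e}$. Then there are $w_{0},\delta\in\Q_{p}$, $\tau\in\Z_{p}$ and an integer $k\geq1$ such that $w=w_{0}+\delta(a-1)^{k}a^{-k\tau}$ satisfies
$$
\ct(w)=0,\qquad G_{X}(x)=\ct(e^{xw}).
$$
\end{theorem}

\subsection{Regular arrays}
Let $K=\Q_{p}((T))[x]$. A sequence in $K$ \textit{converges} if its pole orders in $T$ and its degrees in $x$ are bounded and each coefficient converges in $\Q_{p}$. Continuity of a map to $K$, and uniform convergence, are understood in the same way. Put $n=n_{\nu}=p^{\nu}$, where $\nu$ runs through an increasing sequence.

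\begin{definition}
A sequence of vectors $z=(z_{i})_{1\leq i\leq n}$ with entries in $K$ is \textit{regular} if there is a continuous $f:\Z_{p}\rightarrow K$ such that $z_{i}-f(i)\rightarrow0$ uniformly in $i$. Its \textit{value} is $\bar z=f(1)=\lim z_{1}$.

A sequence of matrices $Z=(Z_{ii'})_{1\leq i,i'\leq n}$ is \textit{regular} if there are continuous functions $F_{-},F_{+}$ on $\Z_{p}^{2}$ and $F_{0}$ on $\Z_{p}$ which approximate its entries uniformly as $\nu\rightarrow\infty$: namely $Z_{ii'}$ is approximated by $F_{-}(i,i')$ for $i'<i$, by $F_{0}(i)$ for $i'=i$, and by $F_{+}(i,i')$ for $i'>i$. Its \textit{symbol} is
$$
\sigma(Z)=F_{0}(1)-F_{+}(1,1).
$$
\end{definition}

\begin{lemma}\label{sums}
Let $z,z'$ be regular vectors and let $Z$ be a regular matrix. Then $\sum_{i}z_{i}z'_{i}\rightarrow0$. The vector $Zz$ is regular, and its value is $\sigma(Z)\bar z$.
\end{lemma}
\begin{proof}
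Let $g$ be a continuous $\Q_{p}$-valued function on $\Z_{p}^{2}$. The partial sums $\sum_{i'=1}^{m}g(i,i')$ extend to a continuous function $(\mathsf{S}g)(i,m)$ on $\Z_{p}^{2}$, with $(\mathsf{S}g)(i,0)=0$. This is clear for $g=\binom{i}{r}\binom{i'}{r'}$. These functions span a dense subspace by Mahler's theorem, and summation does not increase the supremum norm.

We apply this to each coefficient. By the ultrametric inequality, uniformly small errors remain uniformly small after summation. Since $n\rightarrow0$ in $\Z_{p}$, sums over the whole range $1\leq i\leq n$ tend to zero, which is the first claim. If $f$ approximates $z$, put $g_{\pm}(i,i')=F_{\pm}(i,i')f(i')$. Then $(Zz)_{i}$ is uniformly approximated by
$$
(\mathsf{S}g_{-})(i,i-1)+F_{0}(i)f(i)+(\mathsf{S}g_{+})(i,n)-(\mathsf{S}g_{+})(i,i).
$$
The third term tends to zero uniformly. At $i=1$ the other three add up to $\sigma(Z)f(1)$.
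\end{proof}

\subsection{Homogeneous collections of spheres}
Assume the hypothesis of Theorem \ref{limit}. Apply Section 3.2 to a large collection and order the set $I$. We consider the following \textit{data}: the entries of $L$ in the adapted basis, the triple cup products of basis elements, the numbers $m_{ij}$, and the series $g_{j}$ for $j\in J$.

Each datum is a power series in the $T_{i}$, possibly constant, and is labelled by at most three indices from $I$. Apart from these labels it is specified by a \textit{type}. The type records which basis vectors of $V$, which of the letters $D$ and $E$, and which $j\in J$ occur. The number of types is bounded in terms of $X$.

Call $I_{0}\subset I$ \textit{$\nu$-homogeneous} if the following holds. Consider a datum with labels in $I_{0}$, and a monomial of degree at most $\nu$ in the $T_{i}$ with $i\in I_{0}$. Then the coefficient of this monomial, modulo $p^{\nu}$, depends only on its \textit{pattern}. The pattern consists of the type, the exponents, and the relative order of the labels and the variables, including coincidences.

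The number of patterns and the number of residues are bounded in terms of $X$, $p$ and $\nu$. So Ramsey's theorem, applied to subsets of each size up to $\nu+3$, shows that a large enough collection has a $\nu$-homogeneous subset $I_{0}$ of size $n=p^{\nu}$. We choose one for every $\nu$, identify it with $\lbrace1,\dots,n\rbrace$, and restrict to the curve (\ref{curve}). By a diagonal argument we pass to a subsequence along which $|J|$ is constant and the coefficient of each pattern converges in $\Q_{p}$. In particular $m_{ij}$ tends to some $m_{j}\in\Z_{p}$, uniformly in $i\in I_{0}$, and $N_{j}\rightarrow0$. We also arrange that each $N_{j}$ is always zero or never zero.

\begin{lemma}\label{regular}
On the curve (\ref{curve}), data with one label form regular vectors, and data with two labels form regular matrices. Data without labels converge to the limit of their values at $T=0$. The entries of $D_{*}\cup$ with one or two labels are regular as well, and its entries from $V$ to $V$ tend to zero.
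\end{lemma}
\begin{proof}
Consider a datum with labels $i<i'$. Its coefficient of $T^{r}$ is a sum over finitely many patterns. Up to an error which tends to zero uniformly, a pattern contributes its limiting coefficient times the number of monomials with that pattern. This number is
$$
\binom{i-1}{r_{1}}\binom{i'-i-1}{r_{2}}\binom{n-i'}{r_{3}},
$$
where $r_{1},r_{2},r_{3}$ count the variables in the three gaps left by the labels. It is a continuous function of $(i,i',n)\in\Z_{p}^{3}$, and $n\rightarrow0$. The other cases with labels are the same. Without labels the number is $\binom{n}{r_{1}}$, which tends to zero unless $r_{1}=0$. An entry of $D_{*}\cup$ is a triple product summed over one index in $I_{0}$, and that index is counted like a variable.
\end{proof}

\subsection{The limiting matrices}
Call a sequence of elements of $(W^{\perp}/W)\otimes K$ \textit{admissible} if its $V$-components converge, and its $D$-coefficients and $E$-coefficients form two regular vectors. Its \textit{reduction} in $(V\otimes K)\oplus K\oplus K$ consists of the limit of the $V$-components and the two values.

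For degree reasons $L$ has no block from $D$ to $E$. We write the symbols of its other three blocks between $D$ and $E$ as
$$
xw\quad(D\rightarrow D),\qquad x^{2}c\quad(E\rightarrow D),\qquad xw^{-}\quad(E\rightarrow E).
$$
For $u\in V$ put $B(u)=\lim(Lu,E_{1})$. The series $w,c,w^{-}$ and the $x$-coefficients of $B(u)$ are bounded. Apply Lemma \ref{sums} to the vector $D_{*}$, all of whose coefficients equal one. Together with (\ref{LD}) this gives
\begin{equation}\label{derivative}
xw=\lim(LD_{*},E_{1})=\partial B(H),\qquad\text{so}\qquad\ct(w)=0.
\end{equation}
Finally, let $-q$ and $\tau$ be the symbols of the blocks of $H\cup$ and $D_{*}\cup$ from $D$ to $E$. Both lie in $\Z_{p}$.

\begin{proposition}\label{matrices}
The operators $U$ and $C$ preserve admissible sequences. They act on reductions by the commuting matrices
$$
\bar U=\begin{pmatrix}U_{X}&0&0\\ \theta B& xw&2x^{2}c\\ *&-q&xw^{-}\end{pmatrix},\qquad
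\bar C=\begin{pmatrix}0&0&0\\ \varepsilon+\partial B& x\,\partial w&x^{2}\partial c\\ *&\varphi&x\,\partial w^{-}\end{pmatrix},
$$
where $\varphi=\tau-a/(a-1)$.
\end{proposition}
\begin{proof}
We go through the terms of (\ref{UC}), using Lemmas \ref{sums} and \ref{regular}. The block of $L$ from $V$ to $V$ tends to its value at $T=0$. Hence the corresponding blocks of $U$ and $C$ tend to $U_{X}$ and to zero. The blocks from $D$ and $E$ to $V$ pair an admissible sequence with regular vectors, so they contribute zero in the limit. The blocks from $V$ to $D$ and $E$ are regular vectors. The only cup product which contributes from $V$ to $D$ is $D_{*}\cup1=D_{*}$, and it gives $\varepsilon$.

The blocks between $D$ and $E$ are regular matrices, and taking symbols commutes with $\partial$ and $\theta$. The third term of $C$ is diagonal from $D$ to $E$, with symbol $a/(1-a)$. In the last term, $\eta_{j}$ is zero or converges to $-1/\log(1+T)$, since $N_{j}\rightarrow0$. By (\ref{Ej}) the corresponding matrix has entries $\eta_{j}m_{ij}m_{i'j}$. It is regular with $F_{-}=F_{0}=F_{+}$ constant, so its symbol is zero. This gives the two matrices.

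The reductions of $V$, $D_{*}$ and $\sum_{i\in I_{0}}E_{i}$ span $(V\otimes K)\oplus K\oplus K$. So $UC=CU$ implies $\bar U\bar C=\bar C\bar U$.
\end{proof}

Now we use the assumption on the homology classes.

\begin{lemma}\label{inert}
We have $c=0$, and $w^{-}$ is a constant $w_{0}\in\Q_{p}$.
\end{lemma}
\begin{proof}
Since $[S_{1}]$ is non-zero modulo $p^{e}$, the relation (\ref{relation}) shows that some $m_{1j}$ is not divisible by $p^{e}$. Hence $m_{j}\neq0$ for some $j\in J$. By (\ref{Ej}) the class $E_{j}$ defines an admissible sequence with reduction $(0,0,m_{j})$. So Lemma \ref{sums} gives
$$
\lim(LE_{j},E_{1})=m_{j}x^{2}c,\qquad\lim(LE_{j},D_{1})=m_{j}xw^{-}.
$$
On the curve we have $Q^{E_{j}}=a^{N_{j}}\rightarrow1$. By Lemma \ref{divisible}, $(LE_{j},E_{1})$ is $1-Q^{E_{j}}$ times a series with coefficients in $\frac1{12}\Z_{(p)}[x]$. So it tends to zero, and $c=0$. By (\ref{defg}) and (\ref{LD}),
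$$
(LE_{j},D_{1})=m_{1j}Q^{E_{j}}g_{j}+(Q^{E_{j}}-1)\,\partial_{D_{1}}g_{j}.
$$
The second term tends to zero. The series $g_{j}$ has no labels, so by Lemma \ref{regular} it tends to $xw_{0}$ for a constant $w_{0}$. Therefore $w^{-}=w_{0}$.
\end{proof}

\subsection{Solving the limiting equations}

\begin{proof}[Proof of Theorem \ref{limit}]
We compare two entries of $\bar U\bar C=\bar C\bar U$, using Lemma \ref{inert}. The entry from $D$ to $E$ gives $-q\,\partial w+w_{0}\varphi=\varphi w$. With $\Delta=w-w_{0}$ this reads
$$
q\,\partial\Delta=\Big(\frac{a}{a-1}-\tau\Big)\Delta .
$$
If $\Delta=0$ we take $\delta=0$ and $k=1$. Otherwise write $\Delta=\delta T^{k}+O(T^{k+1})$ with $\delta\neq0$. The coefficient of $T^{k-1}$ gives $qk=1$, so $k\geq1$. The equation now says that $\Delta/\big((a-1)^{k}a^{-k\tau}\big)$ is annihilated by $\partial$. Hence
$$
w=w_{0}+\delta(a-1)^{k}a^{-k\tau}.
$$

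Next put $b=\varepsilon+\partial B$. The entry from $V$ to $D$ gives
\begin{equation}\label{second}
xw\,b=b\circ U_{X}+x(\partial w)\,\theta B .
\end{equation}
Define $\mathfrak{m}=\ct(e^{xw}b)\in V^{*}\otimes\Q_{p}[[x]]$. This makes sense because each coefficient of $x$ is a bounded series. By (\ref{second}),
$$
\begin{aligned}
\theta\mathfrak{m}&=\ct\big(e^{xw}(xw\,b+\partial\theta B)\big)\\
&=\mathfrak{m}\circ U_{X}+\ct\big(\partial(e^{xw}\,\theta B)\big)=\mathfrak{m}\circ U_{X}.
\end{aligned}
$$
Since $B$ vanishes at $x=0$, we also have $\mathfrak{m}|_{x=0}=\varepsilon$. So $\mathfrak{m}$ is the solution of (\ref{qde}). Finally $L1=0$ gives $b(1)=1$, and therefore $G_{X}=\mathfrak{m}(1)=\ct(e^{xw})$. The equality $\ct(w)=0$ is (\ref{derivative}).
\end{proof}

\section{Bounds on the number of spheres}

\subsection{Binomial periods}
For a Laurent polynomial in a fractional power of $a$, let $\ct$ denote its usual constant term.

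\begin{definition}
A \textit{binomial presentation} of a series $G\in\Q[[x]]$ consists of $w_{0}\in\C$, $\delta\in\C^{*}$, an integer $k\geq1$ and a rational number $0<\tau<1$, such that $w=w_{0}+\delta(a-1)^{k}a^{-k\tau}$ satisfies $\ct(w)=0$ and $\ct(e^{xw})=G$. Its \textit{denominator} is the denominator of $\tau$.
\end{definition}

\begin{lemma}\label{presentation}
Under the hypothesis of Theorem \ref{limit}, either $G_{X}=1$, or $G_{X}$ has a binomial presentation whose denominator is prime to $p$.
\end{lemma}
\begin{proof}
Take $w$ from Theorem \ref{limit} and put $\Delta=w-w_{0}$. For $r\geq1$, Lemma \ref{mean} shows that $\ct(\Delta^{r})=0$ unless $\delta\neq0$ and $k\tau r\in\lbrace0,1,\dots,kr\rbrace$. If $\tau=0$ or $\tau=1$, then $\ct(\Delta^{r})=\ct(\Delta)^{r}$. So unless $\delta\neq0$ and $\tau\in\Q\cap(0,1)$, we get $G_{X}=e^{x\ct(w)}=1$. In the remaining case we embed the field $\Q(w_{0},\delta)$ in $\C$ and obtain a binomial presentation. Its denominator is prime to $p$ because $\tau\in\Z_{p}$.
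\end{proof}

\begin{lemma}\label{prime}
For every $G\in\Q[[x]]$ there is a prime which divides the denominators of all binomial presentations of $G$.
\end{lemma}
\begin{proof}
We may assume that a presentation exists. Write $G=\sum G_{r}x^{r}/r!$ and put $F(u)=\sum G_{r}u^{-r-1}$. Given a presentation, let $d$ be the denominator of $k\tau$. It divides the denominator of $\tau$. Put $\kappa=kd$ and $\lambda=\kappa\tau$, so that $0<\lambda<\kappa$ are integers. Expanding $\ct\big((u-w)^{-1}\big)$ gives
\begin{equation}\label{F}
F(u)=\frac{1}{u-w_{0}}\,f\Big(\frac{\rho}{(u-w_{0})^{d}}\Big),\qquad f(y)=\sum_{i\geq0}\binom{\kappa i}{\lambda i}y^{i},
\end{equation}
where $\rho=(-1)^{\kappa-\lambda}\delta^{d}$. If $d\geq2$, then $\ct(w)=0$ forces $w_{0}=0$.

\textit{Step 1. Two presentations with the same $w_{0}$ have the same denominator.} By (\ref{F}) they have the same $d$ and the same sequence $\binom{\kappa i}{\lambda i}\rho^{i}$. Put $s=\tau(1-\tau)$. By Stirling's formula this sequence has the form
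$$
\frac{A^{i}}{\sqrt{2\pi\kappa s\,i}}\Big(1+\frac{1-1/s}{12\kappa\,i}+O(i^{-2})\Big)
$$
for some $A\neq0$. So it determines $\kappa s$ and $(1-1/s)/\kappa$, and hence their product $s-1$. It therefore determines $\lbrace\tau,1-\tau\rbrace$.

\textit{Step 2. Two presentations with $w_{0}\neq w_{0}'$ both have even denominator.} At least one of them has $d=1$, say the first. Then $\kappa=k\geq2$. The ratio of consecutive coefficients of $f$ is a constant times
$$
\prod_{r=1}^{\kappa}\Big(i+\frac r\kappa\Big)\Big/\Big(\prod_{r=1}^{\lambda}\Big(i+\frac r\lambda\Big)\prod_{r=1}^{\kappa-\lambda}\Big(i+\frac r{\kappa-\lambda}\Big)\Big).
$$
After cancelling common factors we obtain a hypergeometric equation for $f$. Its two sets of parameters are disjoint modulo $\Z$, so its monodromy is irreducible \cite[Sections 2 and 3]{BH}. Thus the branches of $f$ span the space of solutions. The singular points are $0$, $\infty$ and one further point $y_{*}$. At $y_{*}$ the monodromy is a reflection with exponent $-1/2$, so it has order two. At $\infty$ it has distinct eigenvalues, which are $\kappa$-th roots of unity. The factor $i+1/\kappa$ does not cancel, so one of them is primitive and the order is $\kappa$.

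By (\ref{F}), the analytic continuation of $F$ therefore has exactly two branch points in $\C$. They are $w_{0}$, where the monodromy on the span of the branches has order $k$, and $w_{0}+\rho/y_{*}$, where it has order two.

Suppose that $d'=1$ too. The same description holds for the second presentation, and $w_{0}\neq w_{0}'$. So the roles of the two branch points are exchanged. Hence $k=k'=2$ and $\tau=\tau'=1/2$.

Suppose that $d'\geq2$. Then $F(\zeta u)=\zeta^{-1}F(u)$ for every $d'$-th root of unity $\zeta$. These rotations preserve the set of two branch points. So $d'=2$ and the rotation exchanges the two points. Their orders are then equal, which gives $k=2$ and $\tau=1/2$. The second denominator is divisible by $d'=2$. This proves Step 2.

If all presentations have the same $w_{0}$, then by Step 1 they have a common denominator, which is at least two. We take any prime factor of it. Otherwise every presentation differs in $w_{0}$ from some other one, and by Step 2 we can take the prime $2$.
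\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Let $p$ be the prime given by Lemma \ref{prime} for $G=G_{X}$. Suppose that for some $e$ there is no bound. Then the hypothesis of Theorem \ref{limit} holds. Since $G_{X}\neq1$, Lemma \ref{presentation} gives a binomial presentation whose denominator is prime to $p$. This contradicts the choice of $p$.
\end{proof}

Corollary \ref{fano} is the case $e=1$.

\begin{proof}[Proof of Corollary \ref{quartic}]
The quantum period of the quartic is
$$
G_{X}=e^{-24x}\sum_{r\geq0}\frac{(4r)!}{(r!)^{5}}x^{r},
$$
see \cite{CCGK}. The associated series $F$ is $\sum_{r}\frac{(4r)!}{(r!)^{4}}(u+24)^{-r-1}$. Up to a rational change of variable and a rational factor, this is the hypergeometric function with parameters $(\frac14,\frac12,\frac34;1,1,1)$. Its monodromy is irreducible and contains a non-trivial unipotent element \cite{BH}, so $F$ is transcendental. On the other hand, a binomial presentation would make $F=\ct\big((u-w)^{-1}\big)$ algebraic, by the residue theorem. So $G_{X}$ has no binomial presentation, and the proof of Theorem \ref{main} applies to every prime.

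A class which is not divisible by $m$ is non-zero modulo one of the finitely many prime powers dividing $m$. This proves the first claim. By Lefschetz theory, the vanishing cycles generate $H_{3}(X;\Z)\cong\Z^{60}$ and form one monodromy orbit up to sign. Hence they are primitive, and so are their images under symplectomorphisms.
\end{proof}

\begin{proof}[Proof of Corollary \ref{recurrence}]
Let $R$ be the set in the statement, and let $p$ be the prime of Theorem \ref{main}. Choose $e$ such that $[S]$ is non-zero modulo $p^{e}$. The same then holds for all $\phi^{k}(S)$. If no difference of two distinct elements of a set $A\subset\Z$ lies in $R$, then the spheres $\phi^{k}(S)$, $k\in A$, are pairwise disjoint, and so $|A|\leq N$. Take a maximal such $A$. Since $R=-R$ and $0\in R$, maximality gives $\Z=A+R$. As $A$ is finite, $R$ has bounded gaps.
\end{proof}

\bibliographystyle{amsplain}
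\begin{thebibliography}{99}

\bibitem{BH} F. Beukers and G. Heckman, \textit{Monodromy for the hypergeometric function ${}_{n}F_{n-1}$}, Invent. Math. 95 (1989), 325--354.

\bibitem{CCGK} T. Coates, A. Corti, S. Galkin and A. Kasprzyk, \textit{Quantum periods for 3-dimensional Fano manifolds}, Geom. Topol. 20 (2016), 103--256.

\bibitem{EP} M. Entov and L. Polterovich, \textit{Rigid subsets of symplectic manifolds}, Compos. Math. 145 (2009), 773--826.

\bibitem{GP} S. Ganatra and D. Pomerleano, \textit{A log PSS morphism with applications to Lagrangian embeddings}, J. Topol. 14 (2021), 291--368.

\bibitem{IX} H. Iritani and J. Xiao, \textit{Extremal transition and quantum cohomology: examples of toric degeneration}, Kyoto J. Math. 56 (2016), 873--905.

\bibitem{IP} V. A. Iskovskikh and Yu. G. Prokhorov, \textit{Fano varieties}, Encyclopaedia Math. Sci. 47, Springer, 1999.

\bibitem{KSW} A. Keating, I. Smith and M. Wemyss, \textit{Splitting symplectic monodromy}, SIGMA (2026), Paper 080, arXiv:2601.20438.

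\bibitem{LLW} Y.-P. Lee, H.-W. Lin and C.-L. Wang, \textit{Towards $A+B$ theory in conifold transitions for Calabi--Yau threefolds}, J. Differential Geom. 110 (2018), 495--541.

\bibitem{LR} A.-M. Li and Y. Ruan, \textit{Symplectic surgery and Gromov--Witten invariants of Calabi--Yau 3-folds}, Invent. Math. 145 (2001), 151--218.

\bibitem{Li} Y. Li, \textit{Exact Calabi--Yau categories and odd-dimensional Lagrangian spheres}, Quantum Topol. 15 (2024).

\bibitem{MS} D. McDuff and D. Salamon, \textit{$J$-holomorphic curves and symplectic topology}, second edition, Amer. Math. Soc., 2012.

\bibitem{N} Y. Namikawa, \textit{Smoothing Fano 3-folds}, J. Algebraic Geom. 6 (1997), 307--324.

\bibitem{OR} J. C. Ottem and J. V. Rennemo, \textit{Fano varieties with torsion in the third cohomology group}, J. Reine Angew. Math. (2024).

\bibitem{Se} P. Seidel, \textit{Disjoinable Lagrangian spheres and dilations}, Invent. Math. 197 (2014), 299--359.

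\bibitem{ST} I. Smith and R. P. Thomas, \textit{Symplectic surgeries from singularities}, Turkish J. Math. 27 (2003), 231--250.

\bibitem{STY} I. Smith, R. P. Thomas and S.-T. Yau, \textit{Symplectic conifold transitions}, J. Differential Geom. 62 (2002), 209--242.

\bibitem{Su} Y. Sun, \textit{Displacement energy of Lagrangian 3-spheres}, arXiv:1911.03516.

\bibitem{To} D. Tonkonog, \textit{String topology with gravitational descendants, and periods of Landau--Ginzburg potentials}, arXiv:1801.06921.

\bibitem{Va} A. N. Varchenko, \textit{Semicontinuity of the spectrum and an upper bound for the number of singular points of a projective hypersurface}, Dokl. Akad. Nauk SSSR 270 (1983), 1294--1297.

\bibitem{Vo} C. Voisin, \textit{A mathematical proof of a formula of Aspinwall and Morrison}, Compositio Math. 104 (1996), 135--151.

\end{thebibliography}

\end{document}
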